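\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Int}{int}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Hyp}{\mathbb H^2}
\newcommand{\one}{\mathbf 1}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}

\title{A separation theorem and non-flat bundles over surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct an action of a closed surface group on a free group that forces
certain orbits to stay apart in every realization by homeomorphisms. As an
application, for each $n\ge 3$ and each $h\ge 2$ we find a smooth bundle over the
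closed surface of genus $h$, with closed connected $n$-dimensional fiber, that has
no flat connection, not even a continuous one. For such a base this was known only
when the fiber is a circle. The examples remain non-flat over every finite cover of
the base, and they are not fiber homotopy equivalent to any flat bundle with compact
fiber.
\end{abstract}

\section{Introduction}

This paper is about the problem of realizing prescribed homotopy data by a group of
homeomorphisms. A bundle $E\to B$ with fiber $M$ is {\em flat} if it is isomorphic to
$(\tilde B\times M)/\pi_1(B)$ for some action of $\pi_1(B)$ on $M$ by homeomorphisms.
The images of the sets $\tilde B\times\{x\}$ are the {\em leaves}. We ask for no
differentiability, so a bundle that is not flat in this sense has no flat connection
of any regularity.

When $M$ is a closed surface of genus at least two, a bundle is flat exactly when its
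monodromy lifts from the mapping class group to the group of homeomorphisms. The
mapping class group itself does not lift. This was proved by Morita \cite{Mor} for
$C^2$ diffeomorphisms, by Franks and Handel \cite{FH} for $C^1$ diffeomorphisms and by
Markovic \cite{Mar} for homeomorphisms, in each case with a lower bound on the genus.
Since every bundle over a graph is flat, the first case of the general problem is that
of a closed surface as base. Whether every surface bundle over a surface is flat is a
well known question; see \S 6.3 of \cite{Farb}, \cite{BCS} and \cite{MT}. The same
question can be asked for any closed fiber.

For circle bundles the answer is no, by the inequality of Milnor \cite{Mil} and Wood
\cite{Wood}. If the base has genus at least two we know of no earlier example with a
closed connected fiber other than the circle. The examples of Bestvina, Church and
Souto \cite{BCS} and of Baykur \cite{Bay} require the connection to preserve a section
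or a symmetry. There are good reasons for this lack of examples. As Kotschick and
Morita \cite{KM} observed, a bundle over a surface becomes flat when enough handles
are added to the base, so characteristic classes give no obstruction (see also
\cite{Nar}). And by work of Burago, Ivanov and Polterovich \cite{BIP} and of Tsuboi
\cite{Ts1}, \cite{Ts2}, the identity component of $\Diff(M)$ is uniformly perfect when
$\dim M\ne 2,4$, so that it has no unbounded quasimorphisms.

Our aim is to give an obstruction of a different kind. In common with the argument of
\cite{FH}, it comes from dynamics in a covering space that is forced by the action on
the fundamental group. We do not look for fixed points however, and we use no
commuting elements.

Let $P$ be a regular right-angled hexagon in the hyperbolic plane $\Hyp$, let $o$ be
its center and let $W$ be the group generated by the reflections in its sides. Let $F$
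be the free group of rank six. If $\Gamma$ is a subgroup of $W$ then we write
\[
\Gamma(r,R)=\{\gamma\in\Gamma : |\dist(o,\gamma o)-r|\le R\}.
\]

\begin{thm}\label{thm:separation}
There are a homomorphism $\phi:W\to\Aut(F)$, an element $w\in F$ and an integer $m_0$
with the following property. Let $\Gamma$ have finite index in $W$, and let
$F\rtimes_\phi\Gamma$ act by homeomorphisms on a locally compact Hausdorff space
$\hat X$ so that $F$ acts properly and cocompactly. Then for every compact set
$Z\subset\hat X$, every $R>0$ and all sufficiently large $r$,
\[
\gamma Z\cap w^m\gamma' Z=\emptyset
\qquad\text{for all $\gamma,\gamma'\in\Gamma(r,R)$ and all $m\ge m_0$.}
\]
\end{thm}

The point is that $m_0$ depends neither on the action nor on $Z$. In the language of
bundles, $F\rtimes\Gamma$ is the deck group of a cover of the total space, and the
subgroup $\Gamma$ determines a section of this cover up to bounded error. The theorem
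says that a leaf cannot be near this section in one direction and near its translate
by $w^m$ in another. The reason is that $\phi$ stretches $w$ faster than the circles of
$\Hyp$ grow, so that a leaf has too little room to get from one section to the other.

Two families of cycles that no leaf can join are unlinked. On the other hand, it is
easy to twist a bundle so that two given families become linked. This leads to our
main application.

\begin{thm}\label{thm:nonflat}
For every $n\ge 3$ and every $h\ge 2$ there is a smooth oriented bundle over the closed
oriented surface of genus $h$ whose fiber is a closed connected $n$-manifold and which
is not flat. Its pullback to any finite cover of the base is not flat either.
\end{thm}

All of these bundles are derived from a single example, which has a stronger property.
Say that a bundle $V$ {\em dominates} a bundle $E$ over the same base if there are
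fiber preserving maps $\iota:E\to V$ and $\rho:V\to E$ such that $\rho\iota$ is
homotopic to the identity through fiber preserving maps. For example, $V$ dominates
$E$ if $V=E\times Y$ or if $V$ is fiber homotopy equivalent to $E$.

\begin{thm}\label{thm:dominate}
Let $M$ be the connected sum of eight copies of $S^1\times S^2$ and let $\Sigma$ be the
closed oriented surface of genus two. There is a smooth oriented $M$-bundle
$E\to\Sigma$ such that no pullback of $E$ to a finite cover of $\Sigma$ is dominated by
a flat bundle with compact Hausdorff fiber.
\end{thm}

Thus there is a homotopy coherent action of a surface group on a closed three-manifold
that is not equivalent to an actual action on any compact space, and this persists for
subgroups of finite index.

\begin{remark}
We do not settle the question for two-dimensional fibers. Our examples are made by
twisting along a loop of diffeomorphisms, and for a hyperbolic surface every such loop
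is contractible. The twisting does not change the monodromy, so we also make no claim
that the monodromy fails to lift.
\end{remark}

Several ingredients have a history. The action $\phi$ is a non-abelian version of a
linear reflection representation in the style of Tits (see \cite{Dav}). That
exponential stretching gives bounds independent of the realization is the idea behind
the semiconjugacy theorem of Franks \cite{Fr} and the global shadowing theorem of
Handel \cite{Han}. The stretching that we use is a quantitative form of the flaring
condition of Bestvina and Feighn \cite{BF}. Coarse sections of group extensions were
studied by Mosher \cite{Mos}, and the device of projecting each fiber to a line is due
to Mitra \cite{Mit}.

\section{A Separation Theorem}\label{sec:separation}

We first define $\phi$ and $w$.

Indices are taken in $\Z/6$. Two indices are {\em adjacent} if they differ by $\pm1$,
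and {\em remote} if they are neither equal nor adjacent. The group $W$ is generated by
reflections $s_i$ subject to the relations $s_i^2=1$ and $s_is_{i+1}=s_{i+1}s_i$. We
write $|g|$ for the word length of $g\in W$ and $O(g)$ for the set of $i$ such that
$|gs_i|>|g|$. An index $i$ fails to be in $O(g)$ exactly when a reduced word for $g$
contains a letter $s_i$ that is followed only by letters $s_{i\pm1}$. Hence
\begin{equation}\label{eq:out}
O(gs_i)=\bigl(O(g)\cup\{j: j\text{ is remote from }i\}\bigr)\setminus\{i\}
\qquad\text{if } i\in O(g).
\end{equation}
This and the other facts about $W$ that we use can be found in \cite{Dav}.

Let $\delta$ be the diameter of $P$ and fix an integer $N\ge e^{6\delta}+1$. Let
$x_0,\dots,x_5$ be a basis of $F$ and write $|u|$ for the length of $u\in F$ in this
basis. Define an endomorphism $\tau_i$ of $F$ by $\tau_i(x_i)=x_i^{-1}$, by
$\tau_i(x_{i\pm1})=x_{i\pm1}$, and, for $k$ remote from $i$, by
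\[
\tau_i(x_k)=
\begin{cases}
x_i^Nx_k & \text{if $i$ is even,}\\
x_kx_i^N & \text{if $i$ is odd.}
\end{cases}
\]
Each $\tau_i$ is an involution. If $i$ and $j$ are adjacent then $\tau_i$ fixes $x_j$,
$\tau_j$ fixes $x_i$, and the two multiply the remaining generators on opposite sides.
So $\tau_i$ and $\tau_j$ commute, and $s_i\mapsto\tau_i$ defines a homomorphism
$\phi:W\to\Aut(F)$, $g\mapsto\phi_g$. Note that
$\phi_{gs_i}^{-1}=\tau_i\phi_g^{-1}$.

We put $w=x_0x_2$. For $g\in W$ let $\omega_g$ be the bi-infinite periodic word obtained
by repeating the cyclic reduction of $\phi_g^{-1}(w)$.

\begin{lemma}\label{lem:words}
For every $g\in W$ the word $\omega_g$ has the following properties.
\begin{enumerate}
\item It contains no letter $x_i^{-1}$.
\item It contains no subword $x_ix_{i\pm1}$ with $i$ even.
\item It contains no subword $x_i^{N+1}$.
\item It contains no subword $x_i^2$ with $i\in O(g)$.
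\end{enumerate}
\end{lemma}

\begin{proof}
This is clear for $g=1$. We assume it for $g$ and prove it for $gs_i$, where
$i\in O(g)$. Reading words backwards interchanges the roles of the even and odd
indices, both in (2) and in the definition of $\tau_i$. So we may assume that $i$ is
even.

By (1), (2) and (4), each $x_i$ in $\omega_g$ is followed by a letter $x_k$ with $k$
remote from $i$. We can therefore divide $\omega_g$ into blocks of the three forms
$x_{i\pm1}$, $x_k$ and $x_ix_k$, with $k$ remote from $i$. Their images under $\tau_i$
are $x_{i\pm1}$, $x_i^Nx_k$ and $x_i^{N-1}x_k$. There is no cancellation between these,
so their concatenation is $\omega_{gs_i}$ and (1) holds.

A two letter subword of $\omega_{gs_i}$ either ends in $x_i$, or is $x_ix_k$ with $k$
remote from $i$, or ends in $x_{i\pm1}$ and already occurs in $\omega_g$. Since $i$ is
even, (2) follows. The maximal runs of $x_i$ have length $N$ or $N-1$. Each $x_k$ with
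$k$ remote from $i$ is preceded by $x_i$, so $x_k^2$ does not occur. The runs of
$x_{i\pm1}$ are the same as in $\omega_g$. Together with \eqref{eq:out} this gives (3)
and (4).
\end{proof}

The next lemma says that all long pieces of $\omega_g$ are stretched as we move away
from the identity of $W$.

\begin{lemma}\label{lem:growth}
Suppose that $g'=gs_{i_1}\cdots s_{i_t}$ and $|g'|=|g|+t$. If $v$ is a finite subword of
$\omega_g$ then
\[
|\tau_{i_t}\cdots\tau_{i_1}(v)|\ \ge\ \frac{(N-1)^{\lfloor t/3\rfloor}}{5N+5}\,|v|-6(N+1)^t .
\]
Moreover $|\phi_g^{-1}(w^m)|\ge m(N-1)^{\lfloor |g|/3\rfloor}$ for all $g\in W$ and
$m\ge1$.
\end{lemma}

\begin{proof}
The length of an element of $F$ is at least the $\ell^1$ norm of its image in the
abelianization $\Z^6$, so it is enough to work there. For $n\in\R^6$ let $S_i(n)$ be the
sum of the three coordinates $n_k$ with $k$ remote from $i$. The linear map induced by
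$\tau_i$ replaces $n_i$ with $NS_i(n)-n_i$ and leaves the other coordinates alone. Its
$\ell^1$ operator norm is at most $N+1$. Define
\[
\cC_g=\{n : n_k\ge0\text{ for all }k,\text{ and } n_i\le S_i(n)\text{ for all }i\in O(g)\}.
\]
If $n\in\cC_g$, $i\in O(g)$ and $n'=\tau_in$ then $n'_i\ge(N-1)S_i(n)$, and so
\begin{equation}\label{eq:step}
n_i'\ge(N-1)n_k\qquad\text{whenever $k$ is equal to or remote from $i$.}
\end{equation}
In particular no coordinate decreases. If $j\in O(g)\setminus\{i\}$ then
$n_j'=n_j\le S_j(n)\le S_j(n')$, and if $j$ is remote from $i$ then
$n_j'\le n_i'\le S_j(n')$. By \eqref{eq:out}, $n'\in\cC_{gs_i}$.

Let $Q(n)$ be the second largest coordinate of $n$, counted with multiplicity. We claim
that three consecutive length increasing steps, starting from $n\in\cC_g$, multiply $Q$
by at least $N-1$. Let $n_k$ and $n_l$ be the two largest coordinates. At most one
index is adjacent to both $k$ and $l$; call it {\em idle}. By \eqref{eq:step}, a step
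whose index $j$ is not idle makes the $j$th coordinate at least $(N-1)Q(n)$. So the
claim holds if the three steps use two different indices that are not idle. Otherwise
the indices are $i,j,i$ or $j,i,j$, where $i$ is idle and $j$ is not. These are remote
from each other because the word is reduced. A step with index $i$ follows one with
index $j$, so by \eqref{eq:step} both the $i$th and the $j$th coordinates end up at
least $(N-1)Q(n)$. This proves the claim. It follows that
\begin{equation}\label{eq:Q}
\|\tau_{i_t}\cdots\tau_{i_1}n\|_1\ge(N-1)^{\lfloor t/3\rfloor}Q(n)
\qquad\text{for all } n\in\cC_g.
\end{equation}
The image of $w^m$ in $\Z^6$ lies in $\cC_1$ and has $Q=m$. This gives the last assertion
of the lemma.

Now let $n$ be the image of $v$, and let $\one=(1,\dots,1)$. If $i\in O(g)$ then by
Lemma~\ref{lem:words} each $x_i$ in $\omega_g$ is followed (for $i$ even) or preceded
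(for $i$ odd) by a letter with index remote from $i$. Thus $n_i\le S_i(n)+1$, and hence
$n+\one\in\cC_g$. Suppose that $v$ has $b$ letters other than its most frequent one. By
Lemma~\ref{lem:words}-(3), $|v|\le(N+1)(b+1)$, so
\[
Q(n+\one)\ge \frac b5+1\ge\frac{|v|}{5N+5}.
\]
Apply \eqref{eq:Q} to $n+\one$ and subtract the image of $\one$, whose norm is at most
$6(N+1)^t$.
\end{proof}

For $g\in W$ define a metric on $F$ by
\[
d_g(u,v)=|\phi_g^{-1}(u^{-1}v)|.
\]
This is the metric of the Cayley tree $T_g$ of $F$ for the basis $\{\phi_g(x_k)\}$. Left
multiplication by $w$ has an axis in $T_g$, and this axis spells out $\omega_g$. Let $p_g$
be the nearest point projection to the axis and define
\[
\ell_g(u,v)=d_g(p_g(u),p_g(v)).
\]
Then $\ell_g$ satisfies the triangle inequality and $\ell_g\le d_g$. Also
$\ell_1(1,w^m)=2m$.

It is convenient to index these functions by points of $\Hyp$. A {\em wall} is the fixed
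line of a reflection in $W$. For $z\ne o$ let $g(z)P$ be the tile that contains the
points of the geodesic segment $[o,z]$ just before $z$, and let $g(o)=1$. We write $d_z$
and $\ell_z$ for $d_{g(z)}$ and $\ell_{g(z)}$.

\begin{lemma}\label{lem:compare}
There is a constant $c>0$, and for each $D>0$ there is a constant $K_D\ge1$, such that
the following hold.
\begin{enumerate}
\item If $\dist(z,z')\le D$ then $d_{z'}\le K_Dd_z$ and $\ell_{z'}\le K_D\ell_z+K_D$.
\item If $z\in[o,z']$ and $\dist(z,z')=D$ then $\ell_{z'}\ge ce^{2D}\ell_z-K_D$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g=g(z)$, $g'=g(z')$ and $t=|g^{-1}g'|$. In both cases $t$ is bounded above in terms
of $D$. The identity of $F$ is $(N+1)^t$-bi-Lipschitz from $d_g$ to $d_{g'}$. For all
large $j$, the point $p_g(u)$ is the center of the tripod spanned by $u$, $w^{-j}$ and
$w^j$ in $T_g$, and similarly for $g'$. A quasi-isometry of trees preserves centers of
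tripods up to an error that depends only on its constants. Hence
\begin{equation}\label{eq:proj}
d_{g'}(p_g(u),p_{g'}(u))\ \text{ is bounded in terms of $D$ alone.}
\end{equation}
This proves (1).

In case (2), every wall that separates $P$ from $gP$ also separates $P$ from $g'P$,
because a geodesic crosses each wall at most once. So $|g'|=|g|+t$. The points $z$ and
$z'$ are joined by a chain of $t+1$ tiles, so $t\ge D/\delta-1$. By the choice of $N$,
\[
(N-1)^{\lfloor t/3\rfloor}\ge (N-1)^{-2}(N-1)^{D/3\delta}\ge (N-1)^{-2}e^{2D}.
\]
The segment of $T_g$ between $p_g(u)$ and $p_g(v)$, suitably oriented, spells a subword of
$\omega_g$ of length $\ell_g(u,v)$. Lemma~\ref{lem:growth} gives a lower bound for
$d_{g'}(p_g(u),p_g(v))$. By \eqref{eq:proj} this distance differs from $\ell_{g'}(u,v)$ by
an amount bounded in terms of $D$. So (2) holds with $c=(N-1)^{-2}(5N+5)^{-1}$.
\end{proof}

Let $z(\theta,r)$ be the point with polar coordinates $\theta\in\R/2\pi\Z$ and $r\ge0$
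about $o$. If $|\theta-\theta'|\le e^{-r}$ then
$\dist(z(\theta,r),z(\theta',r))\le e^{-r}\sinh r\le1$. Thus circles grow like $e^r$,
while the axis of $w$ is stretched at least like $e^{2r}$. The following lemma exploits
the difference, much as one shows that a function with H\"older exponent greater than
one is constant.

\begin{lemma}\label{lem:circle}
There are constants $D,L>0$ such that the following hold for every integer $q\ge1$,
with $r=qD$.
\begin{enumerate}
\item $\ell_o\le L+2^{-q}\ell_{z(\theta,r)}$ for every $\theta$.
\item Let $\sigma:\R/2\pi\Z\to F$ be any function, and suppose that
$\ell_{z(\theta,r)}(\sigma(\theta),\sigma(\theta'))\le C$ whenever
$|\theta-\theta'|\le e^{-r}$. Then
\[
\ell_o(\sigma(\theta),\sigma(\theta'))\le L+4\cdot2^{-q}C
\qquad\text{for all }\theta,\theta'.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Choose $D$ so that $2K_1c^{-1}e^{-D}\le 1/2$. Put $K'=K_D+2K_1e^D$ and $L=8K'$. By
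Lemma~\ref{lem:compare}-(2), for all $j\ge0$,
\begin{equation}\label{eq:inward}
\ell_{z(\theta,jD)}\le c^{-1}e^{-2D}\bigl(\ell_{z(\theta,(j+1)D)}+K_D\bigr).
\end{equation}
Since $c^{-1}e^{-2D}\le1/2$, iterating this proves (1).

For (2), and for $0\le j\le q$, let
\[
f_j=\sup\bigl\{\ell_{z(\theta,jD)}(\sigma(\theta),\sigma(\theta')) : |\theta-\theta'|\le e^{-jD}\bigr\}.
\]
By hypothesis $f_q\le C$. Suppose that $j<q$ and $|\theta-\theta'|\le e^{-jD}$. Divide the
arc from $\theta$ to $\theta'$ into at most $2e^D$ arcs $[\theta_a,\theta_{a+1}]$, each of
length at most $e^{-(j+1)D}$. The points $z(\theta,jD)$ and $z(\theta_a,jD)$ are within
distance one of each other. So Lemma~\ref{lem:compare}-(1) and \eqref{eq:inward} give
\[
\ell_{z(\theta,jD)}(\sigma(\theta_a),\sigma(\theta_{a+1}))
\le K_1c^{-1}e^{-2D}(f_{j+1}+K_D)+K_1 .
\]
Summing over $a$, we obtain $f_j\le\frac12f_{j+1}+K'$. Hence $f_0\le 2K'+2^{-q}C$. Any two
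angles are joined by four arcs of length at most one, and (2) follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:separation}]
Let $D$ and $L$ be as in Lemma~\ref{lem:circle} and fix an integer $m_0\ge 2L+1$. Our
convention is that $\gamma u\gamma^{-1}=\phi_\gamma(u)$ for $\gamma\in\Gamma$ and
$u\in F$. After enlarging $Z$ we may assume that $FZ=\hat X$. After enlarging $R$ we may
assume that $r=qD$ for an integer $q$, and that every point of $\Hyp$ is within $R$ of
$\Gamma o$.

We first observe that there is a constant $C_0$ with the following property. If
$\beta,\beta'\in\Gamma$ and $u,u'\in F$ satisfy
\[
\dist(\beta o,\beta' o)\le 2R+1\qquad\text{and}\qquad u\beta Z\cap u'\beta'Z\ne\emptyset,
\]
then $d_\beta(u,u')\le C_0$. Indeed $Z$ meets
$\phi_\beta^{-1}(u^{-1}u')\,\beta^{-1}\beta'Z$. There are finitely many possibilities for
$\beta^{-1}\beta'$, and $F$ acts properly, so there are finitely many possibilities for
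$\phi_\beta^{-1}(u^{-1}u')$. By Lemma~\ref{lem:compare}-(1) we then have
\begin{equation}\label{eq:lip}
\ell_z(u,u')\le C:=K_RC_0\qquad\text{whenever }\dist(z,\beta o)\le R.
\end{equation}
The constant $C$ depends on the action, on $Z$ and on $R$, but not on $r$ or $m$.

Suppose now that $x\in\gamma Z\cap w^m\gamma'Z$, where $\gamma,\gamma'\in\Gamma(r,R)$ and
$m\ge m_0$. For each $\theta$ choose $\beta(\theta)\in\Gamma$ with
$\dist(\beta(\theta)o,z(\theta,r))\le R$. Since $F\beta(\theta)Z=\hat X$, we can choose
$\sigma(\theta)\in F$ such that
\[
x\in\sigma(\theta)\beta(\theta)Z .
\]
By \eqref{eq:lip}, $\sigma$ satisfies the hypothesis of Lemma~\ref{lem:circle}-(2).

Choose $\theta$ and $\theta'$ so that $\gamma o$ is within $R$ of $z(\theta,r)$ and
$\gamma'o$ is within $R$ of $z(\theta',r)$. Applying \eqref{eq:lip} twice more,
\[
\ell_{z(\theta,r)}(1,\sigma(\theta))\le C
\qquad\text{and}\qquad
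\ell_{z(\theta',r)}(\sigma(\theta'),w^m)\le C.
\]
The two parts of Lemma~\ref{lem:circle} now give
\begin{align*}
2m=\ell_o(1,w^m)
&\le\ell_o(1,\sigma(\theta))+\ell_o(\sigma(\theta),\sigma(\theta'))+\ell_o(\sigma(\theta'),w^m)\\
&\le 3L+6\cdot2^{-q}C .
\end{align*}
This contradicts $m\ge 2L+1$ as soon as $6\cdot 2^{-q}C\le1$.
\end{proof}

\section{Applications}\label{sec:applications}

From now on $\Gamma$ is the kernel of the homomorphism $W\to(\Z/2)^2$ that sends $s_i$ to
$(1,0)$ for $i$ even and to $(0,1)$ for $i$ odd. It preserves orientation. It is torsion
free, because each non-trivial torsion element of $W$ is conjugate to some $s_i$ or
$s_is_{i+1}$. The surface $\Sigma=\Hyp/\Gamma$ is made of four hexagons, so it has area
$4\pi$ and genus two. Give $\Sigma$ a cell structure with a single vertex, at the image of
$o$, and a single $2$-cell. Let $\cG$ be its $1$-skeleton, let $\tilde\cG\subset\Hyp$ be the
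preimage of $\cG$, and let $\Delta\subset\Hyp$ be a lift of the $2$-cell that has $o$ as a
vertex.

Let $M$ be the connected sum of eight copies of $S^1\times S^2$, and write
\[
\pi_1(M)=F*\langle y\rangle*\langle y'\rangle ,
\]
with one generator for each summand. Extend $\phi$ to $\pi_1(M)$ by letting it fix $y$ and
$y'$. Let $\hat M$ be the cover of $M$ with deck group $F$ that corresponds to killing $y$
and $y'$. Let $a$ and $a'$ be the circles $S^1\times\{\mathrm{pt}\}$ in the last two summands.
They lift to circles in $\hat M$. We denote by $\hat a$ and $\hat a'$ lifts that are freely
homotopic to the lifts of $y$ and $y'$ at the base point of $\hat M$.

We will consider smooth oriented $M$-bundles $E\to\Sigma$ together with an isomorphism
\begin{equation}\label{eq:pi1}
\pi_1(E)\cong\pi_1(M)\rtimes_\phi\Gamma
\end{equation}
that is compatible with the inclusion of the fiber and the projection to the base. Such
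bundles exist. Laudenbach \cite{Lau} showed that the natural map
$\pi_0\Diff^+(M)\to\Out(\pi_1(M))$ is onto, and Brendle, Broaddus and Putman \cite{BBP}
proved that it has a homomorphic section. So the outer action defined by $\phi$ lifts to a
homomorphism $\Gamma\to\pi_0\Diff^+(M)$. This determines a bundle over $\cG$ which extends
over the $2$-cell. Since $\pi_1(M)$ has trivial center, an extension of $\Gamma$ by
$\pi_1(M)$ is determined by its outer action, and so \eqref{eq:pi1} holds. We fix one such
bundle and call it $E_0$.

Given $E$ as above, let $\hat E\to E$ be the cover with deck group $F\rtimes\Gamma$ that
corresponds to killing $y$ and $y'$. It is an $\hat M$-bundle over $\Hyp$, and we identify
the fiber over $o$ with $\hat M$. The inclusion of each fiber is a homotopy equivalence. So
the intersection number in the fibers defines a pairing
\[
H_2(\hat E)\times H_1(\hat E)\to\Z ,
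\]
which is invariant under the deck group. The class of $\hat a'$ is fixed by $\Gamma$,
because $\Gamma$ commutes with $y'$.

Each edge of $\cG$ represents an element of $\Gamma$, and this element commutes with $y$ in
$\pi_1(E)$. Hence there is a map
\[
f:\cG\times S^1\to E
\]
that sends the $S^1$ factor to $y$ and sends each edge to the corresponding element of the
subgroup $\Gamma\subset\pi_1(E)$. Since $\Sigma$ is aspherical, homotopy lifting allows us to
assume that $f$ covers the inclusion of $\cG$ in $\Sigma$. It lifts to a $\Gamma$-equivariant
map $\hat f:\tilde\cG\times S^1\to\hat E$ whose restriction to $\{o\}\times S^1$ is freely
homotopic to $\hat a$ in $\hat M$. Let
\[
\kappa=\hat f_*[\partial\Delta\times S^1]\in H_2(\hat E)=H_2(\hat M),
\]
and for $m\ge1$ define
\begin{equation}\label{eq:I}
I_m(E,f)=\sum_{\gamma\in\Gamma}(\gamma\kappa)\cdot(w^m\hat a')
=\sum_{\gamma\in\Gamma}\kappa\cdot\bigl(\phi_\gamma^{-1}(w^m)\,\hat a'\bigr).
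\end{equation}
The class $\kappa$ has non-zero intersection with $u\hat a'$ for only finitely many $u\in F$.
So the last assertion of Lemma~\ref{lem:growth} shows that the sum is finite. It also shows
that, for fixed $E$ and $f$, we have $I_m(E,f)=0$ for all large $m$. One may think of $I_m$ as
the linking number, over a large circle in $\Hyp$, of the family of circles $\hat f$ with the
circle $w^m\hat a'$.

\begin{lemma}\label{lem:vanish}
Suppose that the pullback of $E$ to some finite cover of $\Sigma$ is dominated by a flat
bundle with compact Hausdorff fiber. Then $I_m(E,f)=0$ for every $m\ge m_0$, where $m_0$ is
the constant of Theorem~\ref{thm:separation}.
\end{lemma}

\begin{proof}
Let the finite cover be $\Hyp/\Gamma'$ and let $G=F\rtimes\Gamma'$. The pullback of $E$ is
$E'=\hat E/G$. Let $V=(\Hyp\times X)/\Gamma'$ be the flat bundle, and let $\iota:E'\to V$ and
$\rho:V\to E'$ be as in the definition of domination.

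Pulling back the cover $\hat E\to E'$ by $\rho$, we obtain a principal $G$-cover
$\hat V\to V$ with $\hat V/F=\Hyp\times X$. Since $\Hyp$ is contractible,
$\hat V=\Hyp\times\hat X$ for a principal $F$-cover $\hat X\to X$. The sets
$\Hyp\times\{x\}$ with $x\in\hat X$ are the connected lifts of the corresponding sets in
$\Hyp\times X$, so $G$ permutes them. Thus $G$ acts on $\hat X$ by homeomorphisms, the
projection $\pi:\hat V\to\hat X$ is equivariant, and $F$ acts properly and cocompactly on
$\hat X$. The maps $\iota$ and $\rho$ lift to $G$-equivariant maps
$\hat\iota:\hat E\to\hat V$ and $\hat\rho:\hat V\to\hat E$ over $\Hyp$, with
$\hat\rho\hat\iota$ homotopic to the identity.

Let $D_r$ be the sum of the cells $\gamma\Delta$, $\gamma\in\Gamma$, that meet the closed ball
of radius $r$ about $o$, and let $T_r$ be the $2$-cycle $\hat f(\partial D_r\times S^1)$. Its
homology class is the sum of the corresponding classes $\gamma\kappa$. Since the sum
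\eqref{eq:I} is finite,
\begin{equation}\label{eq:link}
[T_r]\cdot(w^m\hat a')=I_m(E,f)\qquad\text{for all large } r.
\end{equation}
The edges of $\partial D_r$ lie within a bounded distance of the circle of radius $r$, and
$\tilde\cG$ has finitely many $\Gamma'$-orbits of edges. So there are a compact set
$Z\subset\hat X$ and a number $R$, both independent of $r$, such that
\[
\pi\hat\iota(T_r)\subset\bigcup_{\gamma\in\Gamma'(r,R)}\gamma Z .
\]
The set $Z'=\{x\in\hat X:\hat\rho(o,x)\in\hat a'\}$ is compact, because an equivariant map
between proper cocompact $F$-spaces is proper. Enlarge $Z$ so that it contains $Z'$.

Take $r$ large and choose $\gamma'\in\Gamma'(r,R)$. By Theorem~\ref{thm:separation}, the cycle
$\pi\hat\iota(T_r)$ is disjoint from $w^m\gamma'Z'$. The cycle
\[
\hat\rho\bigl(\{\gamma'o\}\times\pi\hat\iota(T_r)\bigr)
\]
lies in the fiber of $\hat E$ over $\gamma'o$. It is homologous in $\hat E$ to
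$\hat\rho\hat\iota(T_r)$, and hence to $T_r$. By equivariance it is disjoint from the circle
$w^m\gamma'\hat a'$, which lies in the same fiber and is homologous to $w^m\hat a'$. So the
left side of \eqref{eq:link} is zero.
\end{proof}

It remains to produce a bundle for which some $I_m$ with $m\ge m_0$ is not zero. Let $b$ be
the sphere $\{\mathrm{pt}\}\times S^2$ in the summand that contains $a'$, and let $\hat b$ be
the lift of $b$ that meets $\hat a'$. With a suitable orientation, $\hat b\cdot u\hat a'$
equals $1$ for $u=1$ and equals $0$ for all other $u\in F$.

Suppose that $\eta=(\eta_t)$ is a loop in $\Diff(M)$, based at the identity, and that all
the $\eta_t$ fix a common point. Then $\eta$ lifts to a loop $\hat\eta$ in $\Diff(\hat M)$
based at the identity. The circles $\hat\eta_t(\hat a)$ sweep out a torus, whose class in
$H_2(\hat M)$ we denote by $\eta(\hat a)$.

\begin{lemma}\label{lem:loop}
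For every $v\in F$ there is such a loop $\eta$ with
\[
\eta(\hat a)\cdot u\hat a'=
\begin{cases}
\pm1&\text{if } u=v,\\
0&\text{if } u\in F\setminus\{v\}.
\end{cases}
\]
\end{lemma}

\begin{proof}
View $M$ as the result of removing the interiors of two balls $B_-$ and $B_+$ from the
connected sum $M'$ of the other seven summands, and attaching a handle $S^2\times[0,1]$. The
circle $a$ consists of an arc in the handle and an arc $\alpha$ from $\partial B_-$ to a point
$p\in\partial B_+$. We will drag $B_+$ over a $2$-sphere.

Let $M''=M'\setminus\Int B_-$, and let $\hat M''$ be its cover with deck group $F$ that
corresponds to killing $y'$. The preimages of $M''\setminus\Int B_+$ in $\hat M''$ and in
$\hat M$ are naturally identified, and they contain all lifts of $\alpha$, $a'$ and $b$. Let
$\hat\alpha$ be the lift of $\alpha$ that lies in $\hat a$, and let $\hat p$ be its endpoint
over $p$. Choose $\beta\in\pi_2(M'',p)$ whose lift at $\hat p$ is homologous to $v\hat b$.

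The space of orientation preserving embeddings of a ball in $\Int M''$ is homotopy equivalent
to the oriented frame bundle. This is a product, since orientable three-manifolds are
parallelizable. So $\beta$ is realized by a $2$-sphere of embeddings of a ball slightly larger
than $B_+$, based at the inclusion. By the isotopy extension theorem there is a smooth family
$H_s$, $s\in[0,1]^2$, of diffeomorphisms of $M''$ with the following properties.
\begin{itemize}
\item Each $H_s$ is the identity near $\partial M''$.
\item $H_s$ is the identity for $s$ on three sides of the square, and is the identity near
$B_+$ for $s$ on the fourth side.
\item The map $s\mapsto H_s(p)$ represents $\beta$.
\end{itemize}
The diffeomorphisms on the fourth side extend by the identity over the handle. They define
the loop $\eta$.

Only the arc $\hat\alpha$ of $\hat a$ moves under $\hat\eta$, and its endpoints stay fixed. So
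$\eta(\hat a)$ is represented by the sphere that $\hat\alpha$ sweeps out. Let $\hat H_s$ be the
lift of $H_s$ to $\hat M''$ that starts at the identity. The map
$(s,x)\mapsto\hat H_s(x)$ on $[0,1]^2\times\hat\alpha$ shows that this sphere is homologous in
$\hat M''$, up to sign, to the sphere $s\mapsto\hat H_s(\hat p)$, and hence to $v\hat b$. Its
intersection numbers with the circles $u\hat a'$ are the same in $\hat M''$ as in $\hat M$. The
lemma follows.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:dominate}]
Choose a map $f$ for the bundle $E_0$, and let $\kappa_0$ be the associated class. Fix
$m\ge m_0$ so large that $I_m(E_0,f)=0$. Let $\eta$ be the loop given by Lemma~\ref{lem:loop}
for $v=w^m$. Trivialize $E_0$ over a small disk in the interior of the $2$-cell of $\Sigma$,
remove the part over this disk, and glue it back using $\eta$. Call the resulting smooth
bundle $E$.

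The bundles $E$ and $E_0$ agree over $\cG$. Since the $\eta_t$ have a common fixed point, the
$2$-cell imposes the same relation on the fundamental group in the two cases. So $E$ inherits
the isomorphism \eqref{eq:pi1}, the covers $\hat E$ and $\hat E_0$ agree over $\tilde\cG$, and we
may use the same maps $f$ and $\hat f$ for $E$.

Over $\partial\Delta$, the trivializations of $\hat E$ and of $\hat E_0$ that extend over $\Delta$
differ by the loop $\hat\eta^{\pm1}$. After a homotopy, this loop is constant outside a short arc
of $\partial\Delta$ at $o$, and over that arc $\hat f$ is the constant family $\hat a$. Hence the
class $\kappa$ associated to $E$ is
\[
\kappa=\kappa_0\pm\eta(\hat a).
\]
By the second expression in \eqref{eq:I} and Lemma~\ref{lem:loop},
\[
I_m(E,f)=I_m(E_0,f)\pm\#\{\gamma\in\Gamma:\phi_\gamma(w^m)=w^m\}.
\]
The first term is zero. The set in the second term is finite by Lemma~\ref{lem:growth}, and it
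contains the identity. So $I_m(E,f)\ne0$, and the theorem follows from Lemma~\ref{lem:vanish}.
\end{proof}

\begin{proof}[\bf Proof of Theorem~\ref{thm:nonflat}]
The closed oriented surface of genus $h$ is a cover of $\Sigma$ of degree $h-1$. Let $E'$ be the
pullback of the bundle of Theorem~\ref{thm:dominate} to this cover. Let $Y$ be a closed connected
oriented manifold of dimension $n-3$, which is a point if $n=3$. Then $E'\times Y$ is a smooth
oriented bundle with fiber $M\times Y$. Over every finite cover of the base it dominates the
pullback of $E'$. By Theorem~\ref{thm:dominate}, none of its pullbacks to a finite cover is flat.
\end{proof}

\begin{remark}
Finite covers cannot be replaced by maps of non-zero degree in these theorems. Choose a smooth
connection on $E$. Its holonomy around the $2$-cell defines an element of the universal cover of
the identity component of $\Diff(M)$, and this group is perfect by a theorem of Thurston
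\cite{Th}. Writing the element as a product of $k$ commutators shows, as in \cite{KM}, that $E$
has a smooth flat connection after it is pulled back by a map that collapses $k$ handles. In
particular $E$ is bordant to a flat bundle. Along the added handles $w$ is not stretched, and the
proof of Theorem~\ref{thm:separation} no longer applies.
\end{remark}

\end{document}
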